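\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
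\newcommand{\bM}{\mathbf M}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}

\title[Principal eigenvalues of variance components]
{Optimal estimation of principal eigenvalues in high-dimensional
random effects models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the leading eigenvalues of a variance component matrix can be
estimated consistently in a Gaussian random effects model whose dimension is
proportional to the sample size. The components are unknown, need not commute,
and need not be close to multiples of the identity. For every design we find the
exact minimax threshold, which is given by the Fisher information for a single
trait. We also construct an estimator that removes the bias and aliasing of
MANOVA. When an explicit spectral radius is below one, it yields asymptotically
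normal eigenvalue estimates, standard errors, and consistent estimates of linear
functionals of the eigenvectors. For balanced designs, under a positivity
condition, this spectral radius criterion is sharp at each parameter value and
the asymptotic variance is the smallest possible. The construction inverts the
fixed-point equations of Fan and Johnstone.
\end{abstract}

\maketitle

\section{Introduction}

Quantitative genetics splits the covariance $P$ of $p$ traits into components
$\Sigma_1+\dots+\Sigma_k$. One of them, say $\Sigma_1$, is proportional to the
additive genetic covariance. A selection differential $s$ then produces a
response proportional to $\Sigma_1P^{-1}s$ \cite{Lande}. The leading
eigenvectors of $\Sigma_1$ are the directions in which a population evolves most
readily, and its leading eigenvalues say how readily.

Fan and Johnstone \cite{FJ} described the bulk spectrum of MANOVA estimators of
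$\Sigma_1$ when $p$ is comparable to the sample size. One of their stated aims
was to make it possible to correct sample eigenvalues, as is done in spiked
covariance models. This is harder than for a sample covariance matrix. A leading
MANOVA eigenvalue and its eigenvector depend on all the components, and can be
produced by a component other than $\Sigma_1$. This effect is called aliasing
\cite{FJS,FSW}. Here we ask which eigenvalues of $\Sigma_1$ can be estimated by
any method, and how accurately, when the components are unknown and unstructured.

The data follow the model
\[
Y_{\rm obs}=X\beta+\sum_{r=1}^kU_r\alpha_r,
\]
where $X$ and the $U_r$ are known and the $\alpha_r$ are independent, with
i.i.d.\ $N(0,\Sigma_r)$ rows. Let the $n$ columns of $Q$ be an orthonormal basis
of the orthogonal complement of the columns of $X$. Put $Y=Q^TY_{\rm obs}$ and
$K_r=Q^TU_rU_r^TQ$. Then
\begin{equation}\label{eq:model}
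Y\in\R^{n\times p},\qquad Y\sim N\Big(0,\sum_{r=1}^kK_r\otimes\Sigma_r\Big).
\end{equation}
An estimator is any function of $Y$. We write $\gamma=p/n$,
$K(a)=\sum_ra_rK_r$, $\Sigma(a)=\sum_ra_r\Sigma_r$, and $\tau=n^{-1}\Tr$ for
square matrices of any size. The following is in force throughout.

\begin{assumption}
The number $k$ is fixed and $n\to\infty$. There are constants $c,C>0$ such that
$c\le\gamma\le C$, $\|K_r\|\le C$ and $\|\Sigma_r\|\le C$. The components are
identifiable, in the sense that $\cD=(\tau(K_rK_s))_{r,s}\succeq c\Id_k$.
\end{assumption}

\subsection{Main results}

We first recall the case of i.i.d.\ observations with covariance
$\Id+(\lambda-1)vv^T$. If $\lambda>1+\sqrt\gamma$, the largest sample eigenvalue
separates from the bulk, and a function of it is an asymptotically normal
estimator of $\lambda$ \cite{BBP,BS,Paul}. If $1<\lambda<1+\sqrt\gamma$ and $v$
is uniformly distributed, the spike cannot be detected consistently \cite{OMH}.

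Our first result gives the corresponding threshold for every design. Fix
$m\ge1$ and $w\in[0,\infty)^k$ with $K(w)\succeq c\Id$. Define
\[
\cF_{rs}=\tau\big(K(w)^{-1}K_rK(w)^{-1}K_s\big).
\]
Thus $n\cF/2$ is the Fisher information for one trait whose variance components
are $w$. Set
\begin{equation}\label{eq:zstar}
z_*=\max\big\{x_1:\ x\in[0,\infty)^k,\ (x-w)^T\cF(x-w)\le\gamma\big\}.
\end{equation}
Let $\Theta$ be the set of tuples with $0\preceq\Sigma_r\preceq C\Id$ such that
each $\Sigma_r$ has at most $m$ eigenvalues above $w_r$. We take $C$ large
enough that the set in \eqref{eq:zstar} lies in $[0,C]^k$.

\begin{theorem}\label{thm:threshold}
\begin{enumerate}
\item[(a)] For each fixed $j$ there is an estimator $T$ such that, for all
$\eps>0$,
\[
\sup_{\Theta}\PP\big[\,|T-\max(\lambda_j(\Sigma_1),z_*)|>\eps\,\big]\to0.
\]
\item[(b)] For each $\delta>0$ there is a prior on $\Theta$ under which
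$\lambda_1(\Sigma_1)\ge z_*-\delta$ and the law of $Y$ is contiguous to its law
at $\Sigma_r=w_r\Id$. Hence (a) fails for $j=1$ if $z_*$ is replaced by
$z_*-\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:SE}
When the constraint $x\ge0$ is inactive, $z_*=w_1+\sqrt{\gamma(\cF^{-1})_{11}}$.
An eigenvalue must then exceed the bulk level $w_1$ by $\sqrt{p/2}$ times the
Cram\'er--Rao standard error for a single trait.
\end{remark}

Part (a) rests on an estimator that applies at every parameter value. Let $B$ be
a symmetric $n\times n$ matrix with $\|B\|,\|B^{-1}\|\le C$. The target is
\[
S=\E[n^{-1}Y^TBY]=\sum_r\tau(BK_r)\Sigma_r,
\]
with eigenvalues $\lambda_1\ge\dots\ge\lambda_p$ and unit eigenvectors $v_j$.
Unbiased weights for $\Sigma_1$ give $S=\Sigma_1$. Singular weights can be made
invertible by a small change that preserves $S$ (Lemma \ref{lem:invertible}).

For $z\in\R$ and $a\in\R^k$, define the observable quantities
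\begin{gather}
\bH(z,a)=\begin{pmatrix}z\Id_p&-Y^T/\sqrt n\\-Y/\sqrt n&B^{-1}+K(a)\end{pmatrix},
\qquad \bH^\sharp=\bH(\bH^2+n^{-2/3})^{-1},\label{eq:H}\\
f_r(z,a)=\tau\big[B^{-1}K_rB^{-1}\big(B-\bH^\sharp_{22}(z,a)\big)\big],
\qquad r=1,\dots,k.\label{eq:f}
\end{gather}
The estimator has two steps.
\begin{enumerate}
\item[1.] Let $z$ descend through the grid $n,\,n-1/n,\,\dots,\,-n$. Put
$\hat a(n)=0$. Let $\hat a(z)$ minimize $\|f(z,a)\|$ over the points
$a\in n^{-1}\mathbb Z^k$ with $\|a-\hat a(z+1/n)\|\le n^{-1/2}$.
\item[2.] Let $\hat\lambda_j$ be the largest grid point at which
$\bH(z,\hat a(z))$ has at least $j$ more negative eigenvalues than $B$. If there
is none, put $\hat\lambda_j=-n$.
\end{enumerate}
This takes polynomial time and uses only $Y$, $B$ and the design.

To say when it succeeds, fix $m\ge0$. Let $S^\circ$ be $S$ with its $m$ largest
eigenvalues replaced by $\lambda_\circ=\lambda_{m+1}-1$. For $z>\lambda_{m+1}$
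put $R(z)=(z-S^\circ)^{-1}$ and
\begin{equation}\label{eq:AB}
\cA_{rs}(z)=\tau(R\Sigma_rR\Sigma_s),\qquad \cB_{rs}=\tau(BK_rBK_s).
\end{equation}
Let $\rho(z)$ be the spectral radius of the $k\times k$ matrix $\cA(z)\cB$. Our
hypothesis on a level $z_0\in[-C,C]$ is
\begin{equation}\label{eq:hyp}
\lambda_{m+1}\le z_0-c,\qquad\rho(z_0)\le1-c.
\end{equation}
Neither $m$ nor $z_0$ has to be known.

\begin{theorem}\label{thm:estimator}
Assume \eqref{eq:hyp} and fix $j$.
\begin{enumerate}
\item[(a)] $\max(\hat\lambda_j,z_0)-\max(\lambda_j,z_0)=O_P(n^{-1/2})$.
\item[(b)] Suppose that $\lambda_j\ge\max(z_0,0)+c$ and that $\lambda_j$ is at
distance at least $c$ from the other eigenvalues. Put $x_r=v_j^T\Sigma_rv_j$ and
\begin{equation}\label{eq:sigma}
\sigma^2=2x^T\cB(\Id-\cA(\lambda_j)\cB)^{-1}x.
\end{equation}
Then $\sqrt n(\hat\lambda_j-\lambda_j)/\sigma\to N(0,1)$ in law.
\item[(c)] In the setting of (b), the estimators $\hat\sigma^2$ and $\hat v_j$
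defined below satisfy $\hat\sigma^2-\sigma^2\to0$ in probability. For a suitable
choice of sign of $\hat v_j$, also $u^T\hat v_j-u^Tv_j\to0$ in probability for
every deterministic unit vector $u$.
\end{enumerate}
\end{theorem}

Here are the estimators in (c). Let $\hat a'$ and $\hat\cJ$ be the forward
difference quotients, with step $\lceil n^{3/4}\rceil/n$, of $\hat a(\cdot)$ at
$\hat\lambda_j$ and of $f(\hat\lambda_j,\cdot)$ at $\hat a(\hat\lambda_j)$. Let
$(\hat v_j,\hat y)\in\R^p\times\R^n$ be an eigenvector of
$\bH(\hat\lambda_j,\hat a(\hat\lambda_j))$ for the eigenvalue of least modulus.
Scale it so that $\|\hat v_j\|^2+\hat y^TK(\hat a')\hat y=1$, and put
\[
\hat x=\hat\cJ^{-1}\big(\hat y^TB^{-1}K_rB^{-1}\hat y\big)_{r\le k},\qquad
\hat\sigma^2=2\hat y^TK(\hat x)\hat y.
\]
These are well defined with probability tending to one. The vector $\hat v_j$ is
not a unit vector. Part (c) says that its error is asymptotically orthogonal to
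every fixed direction, so there is no aliasing.

The same matrix estimates the response to selection.

\begin{proposition}\label{prop:response}
Choose $B$ so that $S=-P$, and suppose \eqref{eq:hyp} holds with $m=0$ and
$z_0=0$. Let $B_1$ be symmetric, with $\|B_1\|\le C$ and
$\tau(B_1K_r)=\mathbf 1\{r=1\}$. Then for deterministic unit vectors $u,s$,
\[
n^{-1/2}u^TY^TB_1B^{-1}\bH^\sharp_{21}(0,\hat a(0))\,s
=u^T\Sigma_1P^{-1}s+O_P(n^{-1/2}).
\]
\end{proposition}

For balanced designs, Theorem \ref{thm:balanced} below shows that the condition
$\rho<1$ and the variance \eqref{eq:sigma} are optimal at each parameter value
satisfying a positivity condition. For unbalanced designs we prove only the
minimax statement of Theorem \ref{thm:threshold}. If the constraint $x\ge0$ in
\eqref{eq:zstar} is active, then between $z_*$ and the level in Remark
\ref{rem:SE} we obtain consistency without a rate.

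The closest earlier work is that of Fan, Johnstone and Sun \cite{FJS}. They
discovered aliasing and had the idea of cancelling it by varying the weight
matrix. Their estimator requires every $\Sigma_r$ to be a multiple of the
identity plus a matrix of bounded rank. Fan, Sun and Wang \cite{FSW} allowed
general bulks, and computed the limits of MANOVA outliers and eigenvectors in
terms of the unknown components. Johnstone, Wu and Xie \cite{JWX} fit parametric
models to the bulk spectra, with the largest MANOVA eigenvalue as the default
estimate of a spike. Xie and Johnstone \cite{XJ} shrink the MANOVA eigenvalues
and keep the eigenvectors. To our knowledge, neither a consistent estimator for
unknown general bulks nor a matching lower bound was available.

For $k=1$ and $K_1=B=\Id$, our eigenvalue estimator is essentially that of
\cite{Mestre,BD}. Optimal weights for heteroscedastic PCA with known noise
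variances were found in \cite{HYFB}. Efficient inference for a spike of a
covariance ratio, with identity bulk, was studied in \cite{DJO}.

\subsection{Overview of proof}

The equations of \cite{FJ} say that the resolvent of $n^{-1}Y^T\tilde BY$ behaves
like $(z-\Sigma(b))^{-1}$, where $b\in\R^k$ depends on $z$, $\tilde B$ and the
unknown components. Aliasing is the appearance of unwanted coordinates in $b$.
We read the equations backwards. The choice
\begin{equation}\label{eq:a}
\tilde B=(B^{-1}+K(a(z)))^{-1},\qquad a_r(z)=\tau(\Sigma_rR(z)),
\end{equation}
gives $\Sigma(b)=S$. Thus only $k$ numbers are unknown, and the equations $f=0$
determine them. The condition $\rho<1$ makes this solution stable. The leading
eigenvalues of $S$ then enter $\bH$ as a deterministic perturbation of finite
rank, while spikes of the other components need no separate treatment. Counting
negative eigenvalues of a corrected matrix is in the spirit of the Bethe Hessian
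\cite{SKZ}.

For the lower bounds we move the parameter in the least favorable direction of
classical theory for estimating $\psi^T\Sigma_1\psi$, with $\psi$ random. If the
covariance of $\psi$ is proportional to $R(z)$, the matrix $\cA\cB$ controls both
the new eigenvalue and the second moment of the likelihood ratio. This is why
the bounds match.

\subsection{Outline of paper}

Section \ref{sec:designs} treats particular designs. Section
\ref{sec:resolvent} proves a resolvent approximation, and Section
\ref{sec:estimator} uses it to analyze the estimator. Section \ref{sec:lower}
proves the lower bounds. Appendix \ref{app:threshold} deduces Theorem
\ref{thm:threshold}(a) from Theorem \ref{thm:estimator}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, and $n_-(A)$ for the
number of negative eigenvalues of $A$. Bold matrices have blocks of sizes $p$
and $n$, and matrix error terms are in operator norm. The constants $c,C$ may
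change from line to line. Limits hold along any sequence of models satisfying
the hypotheses with fixed constants, and are therefore uniform.

\section{Specialization to classification designs}\label{sec:designs}

\subsection{One-way classification}

Consider families of equal size $J\ge2$ and an intercept. Let $\Sigma_1$ and
$\Sigma_2$ be the covariances between and within families. For $\gamma\le J-1$,
formula \eqref{eq:zstar} gives
\[
z_*=w_1+\sqrt{\gamma\Big(Jw_1^2+2w_1w_2+\frac{w_2^2}{J-1}\Big)}+o(1).
\]
For $w_1>0$ and a fixed number of individuals, this expression is smallest at
$J=1+w_2/w_1$. So Robertson's rule for a single trait \cite{Robertson}, applied
to the bulk levels, also minimizes the high-dimensional threshold.

Unequal families and general pedigrees correspond to $K_1=K$ and $K_2=\Id$. Let
$w=(0,1)$, and let $s_K^2=\tau(K^2)-\tau(K)^2$ be the variance of the
eigenvalues of $K$. Then $z_*=\sqrt\gamma/s_K$ whenever
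$\gamma\,\tau(K)^2\le s_K^2$.

\subsection{Balanced nested and crossed classification}

Call the design \emph{balanced} if $K_r=\sum_{u=1}^k\kappa_{ur}\pi_u$, where
$(\kappa_{ur})$ is a fixed invertible matrix and the $\pi_u$ are orthogonal
projections of ranks $d_u\ge cn$ that sum to $\Id$. This covers the balanced
nested and crossed designs of \cite{FJ}. In a suitable basis the rows of $Y$ are
independent, and $d_u$ of them have covariance
$\Gamma_u=\sum_r\kappa_{ur}\Sigma_r$. Write
\[
S=\Sigma_1=\sum_u\omega_u\Gamma_u,\qquad
B=\sum_ub_u\pi_u,\qquad b_u=n\omega_u/d_u.
\]
These are the MANOVA weights.

We apply Theorem \ref{thm:estimator} to the rows with $\omega_u\ne0$, using
$(\pi_u,\Gamma_u)$ in place of $(K_r,\Sigma_r)$. The weight matrix is then
invertible. The number $\rho(z)$ is the largest eigenvalue of
\[
\cR_{uu'}(z)=\frac{|\omega_u\omega_{u'}|}{\sqrt{d_ud_{u'}}}
\Tr\big(R\Gamma_uR\Gamma_{u'}\big).
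\]
The asymptotic variance of $\hat\lambda_j$ is
\begin{equation}\label{eq:sigmabal}
\sigma^2/n=2\chi^T(\Id-\cR(\lambda_j))^{-1}\chi,\qquad
\chi_u=|\omega_u|\,v_j^T\Gamma_uv_j/\sqrt{d_u}.
\end{equation}

For a given parameter $\Sigma$, let $\cN$ be the set of tuples $\Sigma'$ with
\[
\Gamma_u'=\Gamma_u+\operatorname{sign}(\omega_u)\,\phi_u\phi_u^T,\qquad
\phi_u\in\R^p,\quad\phi_u\phi_u^T\preceq\sqrt{p/d_u}\;\Gamma_u .
\]
Write $\lambda_j'$ for the eigenvalues of $\Sigma_1'$. We need these tuples to
be legitimate parameters:
\begin{equation}\label{eq:feasible}
p\le d_u\text{ whenever }\omega_u<0,\qquad
\Sigma_r'\succeq0\text{ for all }r\text{ and all }\Sigma'\in\cN.
\end{equation}
In the one-way design, \eqref{eq:feasible} holds for all $\Sigma_1,\Sigma_2$ as
soon as $p$ is at most the residual degrees of freedom. In general
$\Sigma_1'\succeq\Sigma_1$. So the second condition holds if
$\Sigma_r\succeq C'\sqrt\gamma\,\Id$ for $r\ge2$ and a suitable constant $C'$.

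\begin{theorem}\label{thm:balanced}
Let the design be balanced and assume \eqref{eq:feasible}.
\begin{enumerate}
\item[(a)] Let $z\ge\lambda_1+c$ satisfy $\rho(z)\ge1+c$, with $m=0$. There is a
prior on $\cN$ under which $\lambda_1'=z+o(1)$ and the law of $Y$ is contiguous
to its law at $\Sigma$. Hence no estimator of the largest eigenvalue is
uniformly consistent on $\cN$.
\item[(b)] Let $\lambda_1-\lambda_2\ge c$ and $\rho(\lambda_1)\le1-c$, with
$m=1$. Let $T$ be an estimator and $\varsigma>0$. Suppose that
$\sqrt n(T-\lambda_1')\to N(0,\varsigma^2)$ along every sequence in $\cN$ with
$\lambda_1'-\lambda_1=O(n^{-1/2})$ and
$\liminf(\lambda_1'-\lambda_2')>0$. Then $\varsigma^2\ge\limsup\sigma^2$.
\end{enumerate}
\end{theorem}

Both bounds apply even to estimators that know the center $\Sigma$ of $\cN$.
Changing $m$ alters $\cR(z)$ by $O(1/n)$ when $z\ge\lambda_1+c$. So for an
isolated largest eigenvalue, the transition is exactly at $\rho(\lambda_1)=1$.

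If $\sigma$ converges, then $\hat\lambda_1$ satisfies the hypothesis of (b) with
$\varsigma=\lim\sigma$. Indeed, along the sequences in (b),
\[
\sum_u|\omega_u|(\phi_u^Tv_1)^2\le\lambda_1'-\lambda_1\to0.
\]
By the spectral gap, the leading eigenvector, $\chi$ and $\cR$ all change by
$o(1)$, and Theorem \ref{thm:estimator}(b) applies. Thus the factor
$(\Id-\cR)^{-1}$ in \eqref{eq:sigmabal} is the exact cost of the dimension,
relative to the Cram\'er--Rao bound $2\|\chi\|^2$.

\section{Resolvent approximation}\label{sec:resolvent}

\subsection{Background}

Besides standard Gaussian tools, we use one result from free probability.

\begin{theorem}[{\cite[Theorem 2.10]{BBvH}}]\label{thm:BBvH}
Let $H=A_0+\sum_ig_iA_i$, with self-adjoint $d\times d$ matrices $A_i$ and
independent standard Gaussians $g_i$. Let
$H_{\rm free}=A_0\otimes1+\sum_iA_i\otimes s_i$, with free standard semicircular
$s_i$. Put $\sigma_H^2=\|\sum_{i\ge1}A_i^2\|$, and let $v_H^2$ be the norm of
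the covariance matrix of the entries of $H$. For $t\ge0$, with probability at
least $1-e^{-t^2}$, every eigenvalue of $H$ is within
\[
C\big(\sqrt{v_H\sigma_H}\,(\log d)^{3/4}+v_Ht\big)
\]
of the spectrum of $H_{\rm free}$. The constant $C$ is universal.
\end{theorem}

We realize $s_i=l_i+l_i^*$, where the $l_i$ are creation operators on the full
Fock space. They satisfy $l_i^*l_j=\mathbf 1\{i=j\}$.

\subsection{The deterministic equivalent}

Assume \eqref{eq:hyp} and let $z\in[z_0,n]$. Define
\[
\bX=\frac1{\sqrt n}\begin{pmatrix}0&Y^T\\Y&0\end{pmatrix}=\sum_ig_i\bX_i,\qquad
\eta(\bQ)=\diag\Big(\sum_r\tau(K_r\bQ_{22})\Sigma_r,\
\sum_r\tau(\Sigma_r\bQ_{11})K_r\Big),
\]
where the $\bX_i$ are deterministic and the $g_i$ are independent standard
Gaussians. Put $\tilde\eta(\bQ)=\sum_i\bX_i\bQ\bX_i$. By \eqref{eq:model},
$\tilde\eta(\bQ)$ has the same diagonal blocks as $\eta(\bQ)$. Its off-diagonal
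blocks are $n^{-1}\sum_r\Sigma_r\bQ_{21}^TK_r$ and
$n^{-1}\sum_rK_r\bQ_{12}^T\Sigma_r$. Thus $\tilde\eta=\eta+O(1/n)$, with
equality on block-diagonal matrices.

With $a(z)$ as in \eqref{eq:a}, put
\[
\bM=\diag(R(z),B),\qquad
\bH^\circ(z)=\bM^{-1}+\eta(\bM)-\bX
=\diag\big(z+S-S^\circ,\ B^{-1}+K(a(z))\big)-\bX.
\]
Let $U$ have columns $\bv_i=(v_i,0)$ for $i\le m$, and let
$\Delta=\diag(\lambda_i-\lambda_\circ)_{i\le m}\succeq\Id$. Then
\begin{equation}\label{eq:split}
\bH(z,a(z)+h)=\bH^\circ(z)+\diag(0,K(h))-U\Delta U^T .
\end{equation}

\begin{lemma}\label{lem:stable}
The map $\cT(\bQ)=\bM\eta(\bQ)\bM$ satisfies $\|\cT^l\|\le C(1-c)^l$ for all
$l$. The bounded map $\bZ(\bQ)=(1-\cT)^{-1}(\bM\bQ\bM)$ satisfies
\begin{align}
\bZ(\diag(0,Q))_{11}&=R\,\Sigma\big((\Id-\cB\cA)^{-1}q\big)R,
\qquad q_r=\tau(K_rBQB),\label{eq:Z11}\\
\bZ(\diag(0,K(h)))_{22}&=B\,K\big((\Id-\cA\cB)^{-1}h\big)B,\label{eq:Z22}\\
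\bZ(\diag(\Id,K(a'(z))))&=\diag(R^2,0).\label{eq:Zz}
\end{align}
\end{lemma}

\begin{proof}
The matrices $\cA$ and $\cB$ are symmetric with nonnegative entries. In an
eigenbasis of $S$,
\[
h^T\cA h=n^{-1}\sum_{i,j}R_{ii}R_{jj}\Sigma(h)_{ij}^2.
\]
So $\cA(z)$ is positive semidefinite and decreasing in $z$. By the
Perron--Frobenius theorem, $\rho(z)$ is the largest eigenvalue of
$\cA^{1/2}\cB\cA^{1/2}$. This is the maximum of $h^T\cB h$ over the image of the
unit ball under $\cA^{1/2}$. That image shrinks as $z$ grows, so
$\rho(z)\le\rho(z_0)\le1-c$.

The map $\eta$ depends only on the $2k$ numbers $\tau(\Sigma_r\bQ_{11})$ and
$\tau(K_r\bQ_{22})$. On these numbers $\cT$ acts by
$\left(\begin{smallmatrix}0&\cA\\\cB&0\end{smallmatrix}\right)$. This matrix has
fixed size, bounded norm and spectral radius $\sqrt{\rho(z)}$. Its powers
therefore decay geometrically, with uniform constants.

For $\bQ=\diag(0,Q)$, put $\mu_r=\tau(\Sigma_r\bZ_{11})$ and
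$\nu_r=\tau(K_r\bZ_{22})$. The equation for $\bZ$ reads
\[
\bZ_{11}=R\Sigma(\nu)R,\qquad \bZ_{22}=B(Q+K(\mu))B.
\]
Hence $\mu=\cA\nu$ and $\nu=q+\cB\mu$, which gives \eqref{eq:Z11}. If $Q=K(h)$,
then $q=\cB h$ and $h+\mu=(\Id-\cA\cB)^{-1}h$, which gives \eqref{eq:Z22}.
Finally, the argument of $\bZ$ in \eqref{eq:Zz} is the $z$-derivative of
$\bM^{-1}+\eta(\bM)$, so its image is $-\bM'$.
\end{proof}

\begin{lemma}\label{lem:gap}
On an event $\Omega$ of probability at least $1-Ce^{-cn}$, we have
$\|\bX\|\le C$ and, for all $z\in[z_0,n]$,
\[
\|\bH^\circ(z)^{-1}\|\le C,\qquad n_-(\bH^\circ(z))=n_-(B).
\]
\end{lemma}

\begin{proof}
We use a factorization of the kind introduced by Lehner \cite{Lehner}. Let
$\bL=\sum_i\bX_i\otimes l_i$, so that $\bL^*\bQ\bL=\tilde\eta(\bQ)$ for every
matrix $\bQ$. Then
\[
\bH^\circ_{\rm free}=\bM^{-1}+\bL^*\bM\bL-\bL-\bL^*
=(1-\bL^*\bM)\,\bM^{-1}(1-\bM\bL).
\]
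The operator $((\bM\bL)^l)^*(\bM\bL)^l$ is the $l$th iterate of
$\bQ\mapsto\tilde\eta(\bM\bQ\bM)$, applied to $\Id$. For fixed $l$ it equals
$\eta(\cT^{l-1}(\bM^2))+O(1/n)$. By Lemma \ref{lem:stable},
$\|(\bM\bL)^l\|\le1/2$ for some fixed $l$ and all large $n$. Also
$\|\bM\bL\|\le C$. So $1-\bM\bL$ has a bounded inverse, and hence so does
$\bH^\circ_{\rm free}$.

Apply Theorem \ref{thm:BBvH} with $\sigma_H\le C$, $v_H\le Cn^{-1/2}$, and $t$ a
small multiple of $\sqrt n$. This bounds $\|\bH^\circ(z)^{-1}\|$ for each $z$,
and likewise bounds $\|\bX\|$. Since $\bH^\circ$ is Lipschitz in $z$, a union
bound over a grid covers all $z$. The inertia of $\bH^\circ(z)$ is then constant
in $z$. At $z=n$, the first diagonal block is positive and its Schur complement
is $B^{-1}+O(1/n)$.
\end{proof}

For symmetric $\bQ$ with $\|\bQ\|\le c_0$, where $c_0$ is a small constant, put
\[
\bG(z,\bQ)=(\bH^\circ(z)+\bQ)^{-1},\qquad\bG(z)=\bG(z,0).
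\]
Inside expectations, $\bG$ stands for the real part of
$(\bH^\circ+\bQ-in^{-3})^{-1}$. This matrix and its derivatives are bounded
everywhere by powers of $n$. On $\Omega$ they agree with those of the inverse up
to $O(n^{-3})$. We may therefore integrate by parts as though $\bG$ were a
bounded inverse, with negligible errors.

\begin{lemma}\label{lem:resolvent}
Uniformly in $z\in[z_0,n]$ and deterministic $\bQ$ with $\|\bQ\|\le c_0$,
\begin{equation}\label{eq:mean}
\E\bG(z,\bQ)=\bM-\bZ(\bQ)+O(\|\bQ\|^2+1/n).
\end{equation}
For deterministic $A$ of bounded norm and unit vectors $u,u'$, the variables
$n\,\tau(A(\bG-\E\bG))$ and $\sqrt n\,u^T(\bG-\E\bG)u'$ have bounded variance.
They exceed $\log n$ in modulus with probability at most $Ce^{-c\log^2n}$.
\end{lemma}

\begin{proof}
The map $g\mapsto\bX$ is $Cn^{-1/2}$-Lipschitz into the Frobenius norm. By the
resolvent identity, the two variables are $C$-Lipschitz functions of $g$ on
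$\Omega$. Extend them to Lipschitz functions everywhere and apply Gaussian
concentration. This proves the last two assertions.

The definition of $\bH^\circ$ gives
\begin{equation}\label{eq:identity}
\bG-\bM=\bM(\bX-\eta(\bM)-\bQ)\bG.
\end{equation}
As in \cite{HT}, integration by parts gives
$\E[\bX\bG]=\E[\tilde\eta(\bG)\bG]$. By the variance bound, this equals
$\eta(\E\bG)\E\bG+O(1/n)$. So $D=\E\bG-\bM$ satisfies
\begin{equation}\label{eq:D}
D=\bM(\eta(D)-\bQ)(\bM+D)+O(1/n).
\end{equation}
Lemma \ref{lem:stable} yields $\|D\|\le C(\|D\|^2+\|\bQ\|+1/n)$. The matrix $D$
is continuous in $(z,\bQ)$, and block inversion gives $D=O(1/n)$ at $(n,0)$.
For small $c_0$, continuity now forces $\|D\|\le C(\|\bQ\|+1/n)$ everywhere.
Substituting this into \eqref{eq:D} proves \eqref{eq:mean}.
\end{proof}

\section{Analysis of the estimator}\label{sec:estimator}

\subsection{Solving the estimating equations}

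\begin{lemma}\label{lem:ahat}
Put $\cJ(z)=\cD(\Id-\cA(z)\cB)^{-1}$. With probability tending to one, the
following hold at all grid points $z\ge z_0$. For every lattice point
$a=a(z)+h$ with $\|h\|$ at most a small constant,
\begin{equation}\label{eq:flinear}
f(z,a)=\cJ(z)h+O(\|h\|^2+n^{-2/3}).
\end{equation}
Moreover, $\|\hat a(z)-a(z)\|\le Cn^{-2/3}$.
\end{lemma}

\begin{proof}
Let $\bQ=\diag(0,K(h))$. The matrix $\bH^\sharp$ is the real part of
$(\bH-in^{-1/3})^{-1}$. By \eqref{eq:split}, this resolvent differs from
$(\bH^\circ+\bQ-in^{-1/3})^{-1}$ by a matrix of rank at most $m$ and norm at
most $2n^{1/3}$. On $\Omega$, the real part of the second resolvent is
$\bG(z,\bQ)+O(n^{-2/3})$. So replacing $\bH^\sharp$ by $\bG(z,\bQ)$ in
\eqref{eq:f} costs $O(n^{-2/3})$. Now \eqref{eq:flinear} follows from Lemma
\ref{lem:resolvent}, \eqref{eq:Z22}, and a union bound over polynomially many
pairs $(z,a)$.

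For the second claim we induct along the grid, starting from $a(n)=O(1/n)$. The
function $a(\cdot)$ is Lipschitz. So if the claim holds at $z+1/n$, the lattice
point nearest to $a(z)$ is a candidate for $\hat a(z)$, and every candidate is
within $2n^{-1/2}$ of $a(z)$. By \eqref{eq:flinear}, the minimum of $\|f\|$ is
$O(n^{-2/3})$. Since $\|\cJ^{-1}\|\le C$, the minimizer is within $Cn^{-2/3}$ of
$a(z)$. This last constant does not depend on the one in the induction
hypothesis.
\end{proof}

\subsection{Eigenvalues, eigenvectors and the response to selection}

\begin{proof}[Proof of Theorem \ref{thm:estimator}]
\textbf{Step 1: counting eigenvalues.} Let $z\ge z_0$ be a grid point and put
$\bQ=\diag(0,K(\hat a(z)-a(z)))$. Compute the inertia of
\[
\begin{pmatrix}\bH^\circ+\bQ&U\\U^T&\Delta^{-1}\end{pmatrix}
\]
from each of its two Schur complements. With \eqref{eq:split} and Lemma
\ref{lem:gap}, this gives
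\[
n_-(\bH(z,\hat a(z)))-n_-(B)=n_-\big(\Delta^{-1}-U^T\bG(z,\bQ)U\big).
\]
Put $W(z)=U^T(\bG(z)-\bM(z))U$. By Lemma \ref{lem:ahat}, the matrix on the right
is
\begin{equation}\label{eq:small}
\diag\Big(\frac{z-\lambda_i}{(\lambda_i-\lambda_\circ)(z-\lambda_\circ)}
\Big)_{i\le m}-W(z)+O(n^{-2/3}).
\end{equation}
By Lemma \ref{lem:resolvent}, $W=o_P(1)$ uniformly over the grid. So
\eqref{eq:small} is positive definite for $z\ge\lambda_1+1$.

On a bounded interval we need a sharper bound. The $z$-derivative of $W-\E W$
has variance $O(1/n)$, by the Lipschitz argument of Lemma \ref{lem:resolvent}.
Its $L^2$ norm on the interval is thus $O_P(n^{-1/2})$. Since $\E W=O(1/n)$,
uniformly on the interval,
\begin{equation}\label{eq:equi}
W(z)=O_P(n^{-1/2}),\qquad
W(z)-W(z')=O_P\big(n^{-1/2}|z-z'|^{1/2}+n^{-1}\big).
\end{equation}
By Weyl's inequality there is $\eps_n=O_P(n^{-1/2})$ such that the number of
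negative eigenvalues of \eqref{eq:small} lies between
$\#\{i\le m:\lambda_i>z+\eps_n\}$ and $\#\{i\le m:\lambda_i>z-\eps_n\}$. This
proves (a).

Now assume the hypotheses of (b). Write $\lambda=\lambda_j$, $v=v_j$,
$\bv=\bv_j$ and $\varrho=(\lambda-\lambda_\circ)^{-1}$. From here on, $\bG$,
$\bM$, $\bZ$, $\cA$ and $\cJ$ are evaluated at $\lambda$, so that
$\bM\bv=\varrho\bv$. For $|z-\lambda|\le n^{-1/2}\log n$, all diagonal entries
of \eqref{eq:small} except the $j$th are bounded away from zero. The Schur
complement onto the $j$th entry is
$\varrho^2(z-\lambda)-W_{jj}(\lambda)+o_P(n^{-1/2})$, by \eqref{eq:equi}. Hence
\begin{equation}\label{eq:zeta}
\sqrt n(\hat\lambda_j-\lambda)=\zeta+o_P(1),\qquad
\zeta=\sqrt n\,\varrho^{-2}\,\bv^T(\bG-\bM)\bv.
\end{equation}

\textbf{Step 2: quadratic forms.} Let $\bQ$ be deterministic, symmetric and
bounded, and let $t=n^{-1/4}$. By the resolvent identity and Lemma
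\ref{lem:resolvent},
\[
\bv^T\bG\bQ\bG\bv=t^{-1}\bv^T\big(\bG-\bG(\lambda,t\bQ)\big)\bv+O_P(t)
=\bv^T\bZ(\bQ)\bv+o_P(1).
\]
Write $(v_0,y_0)=\bG\bv/\varrho$ and $\tilde x=(\Id-\cA\cB)^{-1}x$. Lemma
\ref{lem:resolvent}, \eqref{eq:Z11} and \eqref{eq:Zz} give, for bounded
deterministic $u$ and symmetric $Q$,
\begin{equation}\label{eq:forms}
\begin{gathered}
u^Tv_0=u^Tv+o_P(1),\qquad y_0^TQy_0=\tau\big(QBK(\tilde x)B\big)+o_P(1),\\
\|v_0\|^2+y_0^TK(a'(\lambda))y_0=1+o_P(1).
\end{gathered}
\end{equation}
In particular, $2y_0^TK(x)y_0=\sigma^2+o_P(1)$.

\textbf{Step 3: normality.} By \eqref{eq:identity},
$\zeta=\sqrt n\,\varrho^{-1}\bv^T(\bX-\eta(\bM))\bG\bv$. Integration by parts
gives
\[
\E[\zeta e^{it\zeta}]
=\frac{\sqrt n}{\varrho}\,
\E\big[\bv^T(\tilde\eta(\bG)-\eta(\bM))\bG\bv\,e^{it\zeta}\big]
+it\,\E[Ve^{it\zeta}]+o(1),
\]
where
\[
V=\frac n{\varrho^3}\sum_l(\bv^T\bX_l\bG\bv)(\bv^T\bG\bX_l\bG\bv)
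=2\sum_r(y_0^TK_ry_0)(v^T\Sigma_rv_0).
\]
The first term is $O(n^{-1/2})$, because
$\E\|\tilde\eta(\bG)-\eta(\bM)\|=O(1/n)$. The variable $V$ is bounded on
$\Omega$ and equals $\sigma^2+o_P(1)$ by \eqref{eq:forms}. So
$\varphi(t)=\E e^{it\zeta}$ satisfies
$\varphi'(t)=-t\sigma^2\varphi(t)+o(1)$, uniformly for bounded $t$. It follows
that $\varphi(t)=e^{-t^2\sigma^2/2}+o(1)$.

The entries of $x$, $\cA$ and $\cB$ are nonnegative. Therefore
\[
\sigma^2\ge2x^T\cB x=2\tau\big((BK(x))^2\big)\ge2\tau(BK(x))^2=2\lambda^2\ge c.
\]
Together with \eqref{eq:zeta}, this proves (b).

\textbf{Step 4: the eigenvector.} Let
$\hat\bH=\bH(\hat\lambda_j,\hat a(\hat\lambda_j))$. Then
\[
\hat\bH=\bH^\circ(\lambda)-U\Delta U^T+O_P(n^{-1/2}),\qquad
U^T\bG U=\varrho\Id+O_P(n^{-1/2}).
\]
Hence $\hat\bH\bG\bv=O_P(n^{-1/2})$, while $\|\bG\bv\|\ge c$. So a unit
eigenvector $\xi$ for the eigenvalue of least modulus satisfies
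$\hat\bH\xi=O_P(n^{-1/2})$. Equivalently,
\[
\xi=\bG U\Delta U^T\xi+O_P(n^{-1/2}).
\]
Multiplying by $U^T$ gives $(\Id-\varrho\Delta)U^T\xi=O_P(n^{-1/2})$. Thus all
coordinates of $U^T\xi$ but the $j$th are $O_P(n^{-1/2})$, and $\xi$ is a
multiple of $\bG\bv$ up to the same error.

By Lemma \ref{lem:ahat}, $\hat a'=a'(\lambda)+o_P(1)$ and
$\hat\cJ=\cJ+o_P(1)$. The last relation in \eqref{eq:forms} now shows that
$(\hat v_j,\hat y)=\pm(v_0,y_0)+o_P(1)$. The second relation gives
\[
\hat y^TB^{-1}K_rB^{-1}\hat y=(\cD\tilde x)_r+o_P(1)=(\cJ x)_r+o_P(1).
\]
So $\hat x=x+o_P(1)$, and (c) follows from \eqref{eq:forms}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:response}]
Here $R(0)=P^{-1}$. Since $m=0$, Lemma \ref{lem:ahat} gives
$\bH^\sharp(0,\hat a(0))=\bG(0)+O_P(n^{-2/3})$. Let $\bQ=\diag(0,B_1B^{-1})$. Up
to this error, the estimator is $u^T(\bX\bQ\bG)_{11}s$. This is
$Cn^{-1/2}$-Lipschitz in $g$ on $\Omega$, so it is within $O_P(n^{-1/2})$ of its
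mean. By integration by parts and Lemma \ref{lem:resolvent},
\[
\E[\bX\bQ\bG]=\E[\tilde\eta(\bQ\bG)\bG]+O(1/n)=\eta(\bQ\bM)\bM+O(1/n).
\]
The first diagonal block of $\eta(\bQ\bM)\bM$ is
$\sum_r\tau(K_rB_1)\Sigma_rP^{-1}=\Sigma_1P^{-1}$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{A second moment bound}

All three lower bounds follow from one lemma. Its proof uses a conditioned
second moment, as in \cite{BMVVX,PWBM}.

Under $\PP_0$, let $Y$ have independent centered Gaussian rows. Row $i$ has
covariance $\Gamma_{u(i)}$, where $u(i)\in\{1,\dots,k\}$. Under $\PP_\psi$, let
its covariance be
\[
\Gamma_{u(i)}+b_i\,\Gamma_{u(i)}\psi\psi^T\Gamma_{u(i)}.
\]
We take $\psi=A\xi+\theta n^{-1/4}v$. Here $\xi$ is uniform on the unit sphere of
$\R^p$, $A$ is a deterministic symmetric matrix, $v$ is a deterministic unit
vector, and $\theta\ge0$ is fixed. Assume that $|b_i|$, $\|\Gamma_u\|$ and
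$\|A\|$ are bounded. Define
\[
\cC_{uu'}=\frac n{p^2}\Tr(A^2\Gamma_uA^2\Gamma_{u'}),\qquad
\cB=\diag\Big(\frac1n\sum_{i:u(i)=u}b_i^2\Big)_{u\le k},\qquad
h_u=\theta^2v^T\Gamma_uv.
\]
Concentration on the sphere and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:size}
\psi^T\Gamma_u\psi=p^{-1}\Tr(A\Gamma_uA)+o_P(1)\le\sqrt{\gamma\cC_{uu}}+o_P(1).
\end{equation}

\begin{lemma}\label{lem:second}
Suppose that
\begin{equation}\label{eq:secondhyp}
\lambda_1(\cC\cB)\le1-c,\qquad
\gamma b_i^2\,\cC_{u(i)u(i)}\le1-c\ \text{ whenever }b_i<0.
\end{equation}
Then $\PP_\psi$ is well defined on an event of probability tending to one.
Condition $\psi$ on any such event. There is a constant $C_0$, independent of
$\theta$, such that for any events $E_n$,
\[
\E_\psi\PP_\psi[E_n]\le
C_0\exp\big(\tfrac14h^T\cB(\Id-\cC\cB)^{-1}h\big)\,\PP_0[E_n]^{1/2}+o(1).
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:size}. For $b_i>0$, generate row $i$
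by adding $\sqrt{b_i}\,g_i\Gamma_{u(i)}\psi$ to a row drawn from $\PP_0$, with
independent standard Gaussians $g_i$. Condition $(g,\xi)$ on the following
events:
\begin{itemize}
\item $\sum_{i:\,b_i>0,\,u(i)=u}b_i^2(g_i^2-1)\le n^{2/3}$ for each $u$;
\item $|v^T\Gamma_uA\xi|\le n^{-1/2}\log n$ for each $u$, and \eqref{eq:size}
holds with a deterministic $o(1)$;
\item the Gram matrix of the vectors $A\Gamma_uA\xi$ is $\gamma\cC+o(1)$.
\end{itemize}
They have probability tending to one, so the mixture changes by $o(1)$ in total
variation. By the Cauchy--Schwarz inequality, it suffices to bound the second
moment of its likelihood ratio by $C_0^2\exp(\frac12h^T\cB(\Id-\cC\cB)^{-1}h)$.

Take independent copies $(g,\psi)$ and $(g',\psi')$. Put
$q_u=\psi^T\Gamma_u\psi'$ and $\mu_i=b_iq_{u(i)}$. The product of the two
likelihood ratios has $\PP_0$-mean
\[
\prod_{b_i>0}e^{g_ig_i'\mu_i}\prod_{b_i<0}(1-\mu_i^2)^{-1/2}.
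\]
Drop the conditioning on $g'$, at the cost of a factor $1+o(1)$, and integrate
over $g'$. By the conditioning on $g$, the result is at most
\[
\Lambda(q)=\exp\Big(\frac12\sum_{b_i>0}\mu_i^2+\frac12n^{2/3}\|q\|^2\Big)
\prod_{b_i<0}(1-\mu_i^2)^{-1/2}.
\]

Given $\xi'$, we can write
\[
q=(\gamma\cC+o(1))^{1/2}\,t+n^{-1/2}(h+o(1)),
\]
where $t\in\R^k$ consists of $k$ orthonormal coordinates of $\xi$. Without
conditioning, $t$ has density at most $Cp^{k/2}(1-\|t\|^2)^{(p-k-2)/2}$. We split
at $\|t\|=Ln^{-1/2}$, where $L$ is a large constant depending on $\theta$.

Suppose $\|t\|>Ln^{-1/2}$. Then \eqref{eq:secondhyp} gives
\[
\sum_i\mu_i^2+n^{2/3}\|q\|^2\le(1-c/2)\,p\|t\|^2,\qquad
|\mu_i|\le\|t\|\ \text{ if }b_i<0.
\]
The function $-y^{-1}\log(1-y)$ is increasing and at least $1$ on $(0,1)$.
Hence $\Lambda(q)\le(1-\|t\|^2)^{-(1-c/2)p/2}$. This region contributes at most
\[
Cp^{k/2}\int_{\R^k} e^{-cp\|t\|^2/8}\,dt\le C,
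\]
with $C$ independent of $\theta$.

Suppose $\|t\|\le Ln^{-1/2}$. Then $\log\Lambda(q)=\frac n2q^T\cB q+o(1)$, and
the density of $t$ is at most $Cp^{k/2}e^{-p\|t\|^2/2}$ for large $n$. With
$Z\sim N(0,\cC)$, this region contributes at most
\[
C\,\E e^{\frac12(Z+h)^T\cB(Z+h)}
=C\det(\Id-\cC\cB)^{-1/2}\exp\big(\tfrac12h^T\cB(\Id-\cC\cB)^{-1}h\big).
\]
The determinant is at least $c^k$ and the exponent is nonnegative, so the lemma
follows.
\end{proof}

\subsection{General designs}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(b)]
Let $x^*$ attain the maximum in \eqref{eq:zstar}. For fixed $s\in(0,1)$ put
$x=w+s(x^*-w)$. Take
\[
\Sigma_r=w_r\Id+(x_r-w_r)\xi\xi^T,
\]
with $\xi$ uniform on the sphere. This tuple lies in $\Theta$, and
$\lambda_1(\Sigma_1)=x_1\ge z_*-\delta$ when $s$ is close to $1$.

Let $b_1,\dots,b_n$ be the eigenvalues of $K(w)^{-1/2}K(x-w)K(w)^{-1/2}$. After a
rotation, $K(w)^{-1/2}Y$ has independent rows with covariances
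$\Id+b_i\xi\xi^T$. We have
\[
\sum_ib_i^2=n(x-w)^T\cF(x-w)\le s^2p.
\]
Also $b_i\ge-s$, because $K(x^*)\succeq0$. So Lemma \ref{lem:second} applies with
one row type, $\Gamma_1=A=\Id$, $\cC=1/\gamma$ and $\theta=0$. This proves
contiguity.

For the last assertion, note that $z_*-w_1\ge\sqrt{\gamma/\cF_{11}}\ge c$. For
$s$ close to $1$, the values of $\max(\lambda_1(\Sigma_1),z_*-\delta)$ under the
prior and at $\Sigma_r=w_r\Id$ therefore differ by a constant. A uniformly
consistent estimator would contradict contiguity.
\end{proof}

\subsection{Balanced designs}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Use $(\pi_u,\Gamma_u)$ in place of $(K_r,\Sigma_r)$ in \eqref{eq:AB}. Apply Lemma
\ref{lem:second} with $b_i=b_{u(i)}$ and $A^2=s\gamma R(z)$, where $s>0$ and $z$
will be chosen with $s^2\rho(z)\le1-c$. The two definitions of $\cB$ agree, and
$\cC=s^2\cA(z)$. Thus $\lambda_1(\cC\cB)=s^2\rho(z)\le1-c$. As $\cB$ is diagonal,
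\[
\gamma b_u^2\cC_{uu}=(p/d_u)\,\cB_{uu}\cC_{uu}\le(1-c)\,p/d_u.
\]
With \eqref{eq:feasible}, this verifies \eqref{eq:secondhyp}. With
\eqref{eq:size}, it shows that the perturbed tuple lies in $\cN$ with
probability tending to one.

Let $\Psi$ be the $p\times k$ matrix with columns $\Gamma_u\psi$. The perturbed
target is
\[
S'=S+\sum_u\omega_ub_u\Gamma_u\psi\psi^T\Gamma_u=S+\Psi\cB\Psi^T.
\]
By concentration on the sphere, we may condition $\psi$ so that the tuple lies
in $\cN$ and
\begin{equation}\label{eq:Psi}
\Psi^TR(z)\Psi=s\cA(z)+o(1),\qquad
\Psi^Tv=\theta n^{-1/4}(v^T\Gamma_uv)_{u\le k}+O(n^{-1/2}\log n).
\end{equation}

(a) Take $s=1/\rho(z)$ and $\theta=0$. Lemma \ref{lem:second} gives contiguity.
For $z'>\lambda_1$, we have $\lambda_1'>z'$ exactly when
\[
\lambda_1\big(\cB^{1/2}\Psi^TR(z')\Psi\cB^{1/2}\big)>1.
\]
At $z'=z$ the left side is $1+o(1)$, by \eqref{eq:Psi}. The level $z$ is bounded,
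since $\rho(z)\ge1$. So for small $\eps>0$ we have
$R(z+\eps)\preceq(1-c\eps)R(z)$ and $R(z-\eps)\succeq(1+c\eps)R(z)$. Hence
$\lambda_1'=z+o(1)$.

(b) Take $z=\lambda_1$, $s=1$ and $v=v_1$, and put $x_u=v^T\Gamma_uv$. Pass to a
subsequence along which $\sigma$ tends to its upper limit. By \eqref{eq:Psi},
\[
\Psi\cB\Psi^T\preceq(1-c/2)(\lambda_1-S^\circ).
\]
So the compression of $S'$ to $v^\perp$ is at most $\lambda_1-c'$ for some
$c'>0$. In particular $\lambda_2'\le\lambda_1-c'$, while
$\lambda_1'\ge\lambda_1$.

Let $y=\Psi^Tv$. Let $S_\perp$ be the compression of $S$ to $v^\perp$, and
$\Psi_\perp$ the projection of $\Psi$ onto $v^\perp$. The Schur complement onto
$v$ and the Woodbury identity give
\[
\lambda_1'-\lambda_1=y^T\cB(\Id-\tilde\cA\cB)^{-1}y,\qquad
\tilde\cA=\Psi_\perp^T(\lambda_1'-S_\perp)^{-1}\Psi_\perp.
\]
We have $\tilde\cA\preceq\cA+o(1)$, so $\lambda_1'-\lambda_1=O(n^{-1/2})$. This
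in turn gives $\tilde\cA=\cA+o(1)$. Therefore
\[
\sqrt n(\lambda_1'-\lambda_1)\to t:=\theta^2\sigma^2/2.
\]
In Lemma \ref{lem:second}, $h=\theta^2x$, and the exponent tends to
$\theta^4\sigma^2/8=t^2/(2\sigma^2)$.

Apply the lemma to $E_n=\{\sqrt n(T-\lambda_1)>2t\}$. The hypothesis on $T$
holds along every sequence in the support of the prior, and at $\Sigma$ itself.
With $\bar\Phi$ the standard normal tail, we obtain
\[
\bar\Phi(t/\varsigma)\le C_0\,e^{t^2/(2\sigma^2)}\,\bar\Phi(2t/\varsigma)^{1/2}
\qquad\text{for every }t>0.
\]
Take logarithms, divide by $t^2$ and let $t\to\infty$. This gives
$-1/(2\varsigma^2)\le1/(2\sigma^2)-1/\varsigma^2$, that is,
$\varsigma^2\ge\sigma^2$.
\end{proof}

\appendix

\section{Attaining the minimax threshold}\label{app:threshold}

\begin{lemma}\label{lem:invertible}
Let $B$ be symmetric and $\eps>0$. For large $n$ there is a symmetric $B'$ with
$\|B'-B\|\le3\eps$, $\|B'^{-1}\|\le2/\eps$, and $\tau(B'K_r)=\tau(BK_r)$ for all
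$r$.
\end{lemma}

\begin{proof}
Keep the eigenvectors of $B$. Let its eigenvalues in $[-\eps,\eps]$ vary within
that interval, subject to the $k$ trace constraints. At a vertex of this
polytope, all but at most $k$ of them equal $\pm\eps$. Move the remaining ones to
$\eps$, which changes the traces by $O(\eps/n)$. Since $\cD\succeq c\Id$, we can
restore the traces by adding $K(h)$ with $\|h\|=O(\eps/n)$.
\end{proof}

\begin{lemma}\label{lem:continuation}
Let $A(t)=A+tN$ and $\tilde A(t)=\tilde A+t\tilde N$ be bounded self-adjoint
operators with $N,\tilde N\succeq0$. Suppose that for $t\in[0,1]$ their spectra
above $z_0$ consist of finitely many eigenvalues of finite multiplicity. If
these eigenvalues agree, with multiplicity, for all $t\in[t_0,1]$ and some
$t_0<1$, then they agree at $t=0$.
\end{lemma}

\begin{proof}
We use Rellich's theorem \cite[Chapter VII, \S3]{Kato}: near an isolated
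eigenvalue of finite multiplicity, the eigenvalues of a self-adjoint analytic
family are given by finitely many real-analytic functions of $t$. Here these
branches are nondecreasing. So each branch of $A(t)$ that starts above $z_0$ at
$t=0$ stays above $z_0$ and continues analytically over $[0,1]$.

Let $\mu$ be such a branch, repeated $\nu$ times. Let $t_1$ be the infimum of the
$t\in[0,1]$ such that $\mu$ is an eigenvalue of $\tilde A(\cdot)$, of multiplicity
at least $\nu$, throughout $[t,1]$. Then $t_1\le t_0$. Among the branches of
$\tilde A(\cdot)$ through $(t_1,\mu(t_1))$, some $\nu$ agree with $\mu$ along a
sequence decreasing to $t_1$. They therefore agree with $\mu$ near $t_1$. This
forces $t_1=0$, and shows that $\mu$ is a branch of $\tilde A(\cdot)$ near $0$,
repeated at least $\nu$ times. Sum over the distinct branches, and then exchange
the two families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(a)]
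By a diagonal argument, it suffices to estimate
$\max(\lambda_j(\Sigma_1),z_0)$ for $z_0=z_*+\delta$ and fixed $\delta>0$.

\textbf{Step 1: nonnegative combinations.} For bounded $g\in[0,\infty)^k$, take
the MINQUE weights \cite{Rao}
\[
B=K(w)^{-1}K(\cF^{-1}g)K(w)^{-1}.
\]
They give $S=\Sigma(g)$ and $w^T\cB w=g^T\cF^{-1}g$. On $\Theta$ we have
$\lambda_{km+1}(S)\le g^Tw$. Define $R$ with $km$ in place of $m$. Each
$\Sigma_r$ is at most $w_r\Id$ plus a bounded matrix of rank at most $m$. So for
$z\ge g^Tw+c$,
\[
0\le\cA_{rs}(z)\le\frac{\gamma w_rw_s}{(z-g^Tw)^2}+O(1/n).
\]
The spectral radius of a nonnegative matrix is monotone in its entries. Hence
\[
\rho(z)\le\frac{\gamma\,g^T\cF^{-1}g}{(z-g^Tw)^2}+o(1).
\]
Put $z(g)=g^Tw+\sqrt{\gamma\,g^T\cF^{-1}g}$. If $z(g)\le z_0-\delta/2$, then
\eqref{eq:hyp} holds uniformly on $\Theta$. It still holds after $B$ is modified
by Lemma \ref{lem:invertible} with a small fixed $\eps$. By Theorem
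\ref{thm:estimator}(a), we can then estimate each
$\max(\lambda_i(\Sigma(g)),z_0)$, uniformly on $\Theta$.

\textbf{Step 2: duality.} The number $z(g)$ is the maximum of $g^Tx$ over the
ellipsoid in \eqref{eq:zstar}. The constraint $x_1\ge0$ is redundant there, and
the other constraints are strictly feasible. Lagrange duality gives
\[
z_*=\min\{z(g):g\in[0,\infty)^k,\ g_1=1\}.
\]
Let $g$ be a minimizer, which is bounded because $\gamma\cF^{-1}\succeq c\Id$.
Put $g(t)=(1,tg_2,\dots,tg_k)$ and $N=\sum_{r\ge2}g_r\Sigma_r\succeq0$. As
$z(\cdot)$ is Lipschitz, there is a fixed $t_0<1$ with
$z(g(t))\le z_0-\delta/2$ for $t\in[t_0,1]$. Define
\[
\ell_i(t)=\max(\lambda_i(\Sigma_1+tN),z_0).
\]
These functions are uniformly Lipschitz, and they equal $z_0$ for $i>km$. Apply
Step 1 on a grid in $t$ whose mesh tends to zero slowly. This gives estimates
$\hat\ell_i$ that are consistent in the supremum norm on $[t_0,1]$, uniformly on
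$\Theta$.

\textbf{Step 3: continuation to $t=0$.} Choose $\tilde\Sigma\in\Theta$ whose
functions $\tilde\ell_i$ minimize
$\max_{i\le km}\sup_{[t_0,1]}|\tilde\ell_i-\hat\ell_i|$, and put
$T=\tilde\ell_j(0)$. It remains to prove a deterministic statement. If two
sequences in $\Theta$ satisfy $\ell_i-\tilde\ell_i\to0$ on $[t_0,1]$ for all
$i$, then $\ell_j(0)-\tilde\ell_j(0)\to0$.

Fix a nonprincipal ultrafilter, and replace $z_0$ by its limit. The two sequences
define families $A+tN$ and $\tilde A+t\tilde N$ on the ultraproduct of the Hilbert
spaces $\mathbb C^p$. For $t\in[0,1]$, each matrix $\Sigma_1+tN$ has at most $km$
eigenvalues above $g^Tw$, and $g^Tw\le z_*$. Continuous functional calculus
commutes with ultraproducts. So the spectra of the limiting operators above $z_0$
are finite, and consist of the limits of the matrix eigenvalues, with
multiplicity. Lemma \ref{lem:continuation} shows that
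$\ell_j(0)-\tilde\ell_j(0)$ tends to zero along the ultrafilter. As the
ultrafilter was arbitrary, the proof is complete.
\end{proof}

\end{document}
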